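\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\Pol}{\mathcal P}
\newcommand{\bT}{\mathbf T}
\newcommand{\ba}{\mathbf a}
\newcommand{\bA}{\mathbf A}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bO}{\mathbf O}
\newcommand{\bS}{\mathbf S}
\newcommand{\gm}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

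\begin{document}

\title[The XXZ chain at roots of unity and quantum circuits]
{The critical XXZ chain at roots of unity\\
and quantum circuits of polynomial size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the spin-$\frac12$ XXZ chain with $n$ sites, anisotropy
$\Delta=\cos(\pi/\ell)$ for a fixed $\ell\ge3$, and a boundary twist $\omega$
such that $\omega^\ell=(-1)^{n+1}$. This includes all periodic chains of odd
length. We prove that the Bethe algebra has simple spectrum, and that any two
of its eigenlines are distinguished, with a margin $n^{-C}$, by explicit
conserved operators of polynomial norm. We deduce that one quantum circuit of
polynomial size maps the computational basis to an eigenbasis of the
Hamiltonian, that each energy level can be computed classically in polynomial
time, and that the evolution for time $t$ can be implemented with a number of
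gates polynomial in $n$ and $\log t$.
\end{abstract}

\maketitle

\section{Introduction}

Spin chains which reduce to free fermions are diagonalized by quantum circuits
of polynomial size, see \cite{VCL}. In this paper we construct such circuits
for an infinite family of interacting critical chains.

The XXZ Hamiltonian acts on $(\C^2)^{\otimes n}$ by the formula
\begin{equation}\label{ham}
\bH=\sum_{j=1}^n\bigl(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}
+\Delta\,\sigma^z_j\sigma^z_{j+1}\bigr),\qquad
\sigma^\pm_{n+1}=\omega^{\pm1}\sigma_1^\pm,\quad\sigma^z_{n+1}=\sigma^z_1 .
\end{equation}
Circuits preparing its Bethe eigenstates were given in \cite{VB}, \cite{SG},
\cite{RN}. They take a solution of the Bethe equations as an input, and their
cost is in general exponential when the number of magnons is proportional to
$n$. Efficient circuits are known for the folded XXZ model, a limit
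$\Delta\to\infty$ of the chain, see \cite{RS}.

Lutz, Piroli, Styliaris and Cirac \cite{LP} proposed to prepare an arbitrary
eigenstate adiabatically, using the joint spectrum of many conserved operators
instead of the energy alone. They supported this numerically for
Richardson--Gaudin models and observed that the local conserved operators of
the XXZ chain are too large for the purpose. The preparation of all XXZ
eigenstates and the complexity of solving the Bethe equations were left there
as open problems.

We solve both problems for
\begin{equation}\label{range}
\Delta=\cos(\pi/\ell),\qquad \ell=3,4,5,\dots,\qquad \omega^\ell=(-1)^{n+1}.
\end{equation}
The last condition holds for periodic chains of odd length and, if $\ell$ is
odd, for antiperiodic chains of even length. We label an orthonormal eigenbasis
$\psi_I$ of $\bH$ by the sequences $I\in\{\pm1\}^n$. We construct a circuit of
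size polynomial in $n$ and $b$ which implements the map
$|I\rangle\mapsto\psi_I$ with error $2^{-b}$ in operator norm. We also compute
$b$ binary digits of the energy of $\psi_I$ in deterministic polynomial time.
Consequently, $\bH$ can be exponentially fast-forwarded in the sense of
\cite{AA}, \cite{GSS}. No hypothesis on the Bethe roots is used. We know of no
earlier polynomial bound covering all eigenstates for any $0<|\Delta|<1$.

The restriction \eqref{range} is essential for our proof. We do not treat
generic $\Delta$ or periodic chains of even length, which have additional
degeneracies at roots of unity, see \cite{DFM}. Our exponents depend on $\ell$
and are large.

The main step is a quantitative form of simplicity of the spectrum of the Bethe
algebra. The qualitative statement for the isotropic chain is due to Mukhin,
Tarasov and Varchenko \cite{MTV}. Our estimate rests on an orthogonality
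relation with positive weights for two solutions of the fusion equations. That
relation may be regarded as a difference analogue of the positivity behind
Faltings' transversality theorem for real projective structures \cite{F}. The
operators which separate the eigenvectors are products of a transfer matrix and
the derivative of a shifted one. Such products give the quasilocal charges of
\cite{IMP}; we evaluate them on the boundary of the strip of quasilocality.

\medskip
Section~\ref{sec:transfer} collects the properties of transfer matrices, and
Section~\ref{sec:charges} introduces the conserved operators and their
circuits. The orthogonality relation is derived in Section~\ref{sec:orth}.
The main results on the spectrum, Theorems~\ref{sep} and~\ref{simple}, are
proved in Section~\ref{sec:sep}. The algorithms, Theorems~\ref{circuit},
\ref{energy} and Corollary~\ref{ff}, are given in Section~\ref{sec:appl}.

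\section{Transfer matrices}\label{sec:transfer}

\subsection{Notation}
Fix an integer $\ell\ge3$ and set $\gm=\pi/\ell$. The letter $C$ denotes
positive constants which depend only on $\ell$ and may change from line to
line. We assume $n\ge3$ unless stated otherwise. The variable $x$ is always
real. For a function $f$, set
\[
f^{[k]}(u)=f(u+ik\gm/2).
\]
Let $\Pol$ be the real span of the functions $e^{ku}$, $k=-n,-n+2,\dots,n$, and
$\Pol_0$ the real span of those with $|k|<n$. For $f\in\Pol$ we have
\begin{equation}\label{sym}
\overline{f^{[k]}(x)}=f^{[-k]}(x),\qquad f^{[2\ell]}=(-1)^nf .
\end{equation}
Given $\theta=(\theta_1,\dots,\theta_n)\in\R^n$, set
$W(u)=\prod_j\sinh(u-\theta_j)\in\Pol$. The zeros of $W^{[k]}$ lie on the lines
$\Im u\equiv-k\gm/2\pmod\pi$.

We will use the maximum principle in the following form: a bounded holomorphic
function on a closed strip is bounded by its supremum on the boundary.

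\subsection{$L$-operators}
Set $\{k\}=\sin k\gm/\sin\gm$. For $1\le d\le\ell+1$, let $V_d$ be the space
with orthonormal basis $|m\rangle$, $m=-\frac{d-1}2,\dots,\frac{d-1}2$, and
with the operators
\[
S^z|m\rangle=m|m\rangle,\qquad
S^\pm|m\rangle=\sqrt{\{\tfrac{d-1}2\mp m\}\{\tfrac{d+1}2\pm m\}}\;|m\pm1\rangle .
\]
The radicands are nonnegative. Define operators on $V_d\otimes\C^2$,
\[
L_d(u)=\begin{pmatrix}\sinh(u+i\gm S^z)&i\sin\gm\,S^-\\
i\sin\gm\,S^+&\sinh(u-i\gm S^z)\end{pmatrix},\qquad
R_d(u)=\frac{L_d(u+i\gm/2)}{\sinh(u+id\gm/2)} .
\]

\begin{lem}\label{unitary}
The operator $R_d(x)$ is unitary.
\end{lem}
\begin{proof}
On the span of $|\mu-\frac12\rangle\otimes{\uparrow}$ and
$|\mu+\frac12\rangle\otimes{\downarrow}$, the operator $L_d(x+i\gm/2)$ has the
matrix
$\left(\begin{smallmatrix}z&i\beta\\ i\beta&\bar z\end{smallmatrix}\right)$,
where $z=\sinh(x+i\gm\mu)$, the number $\beta$ is real, and
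$\beta^2=\sin^2(d\gm/2)-\sin^2\gm\mu$. We have
$|z|^2+\beta^2=|\sinh(x+id\gm/2)|^2$. The two remaining basis vectors are fixed
by $R_d(x)$.
\end{proof}

\subsection{Bethe algebra}
Let $\phi\in\R$. The \emph{transfer matrices} are the following operators on
$\V=(\C^2)^{\otimes n}$, where the second subscript indicates the site:
\[
\bT_d(u)=\tr_{V_d}\bigl(e^{2i\phi S^z}L_{d,n}(u-\theta_n)\cdots
L_{d,1}(u-\theta_1)\bigr).
\]
Thus $\bT_1=W$. Set $\bT_0=0$ and $\bS=\frac12\sum_j\sigma_j^z$.

The next theorem is the standard fusion hierarchy. It holds for generic $\gm$,
and hence for $\gm=\pi/\ell$ by continuity.

\begin{thm}[\cite{KR}, see also \cite{KNS}]\label{fusion}
For all $n\ge1$, $\theta$ and $\phi$, the operators $\bS$ and $\bT_d(u)$,
$d\le\ell+1$, $u\in\C$, commute. For $1\le d\le\ell$, we have
\begin{align}
\bT_2^{[d]}\,\bT_d&=W^{[d-1]}\,\bT_{d+1}^{[1]}+W^{[d+1]}\,\bT_{d-1}^{[-1]},
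\label{fus}\\
\bT_d^{[1]}\,\bT_d^{[-1]}&=W^{[d]}W^{[-d]}+\bT_{d-1}\bT_{d+1}.\label{hir}
\end{align}
\end{thm}

\begin{lem}\label{herm}
The operator $\bT_d(u)$ is a linear combination of $e^{ku}$,
$k=-n,-n+2,\dots,n$, with Hermitian coefficients. Moreover,
$\bT_2(x)/W(x)\to2\cos(\phi\pm\gm\bS)$ as $x\to\pm\infty$.
\end{lem}
\begin{proof}
Off-diagonal entries of $L_d$ occur an even number of times in each nonzero
term of the trace. This gives the form of $\bT_d$, and the limits are
immediate. Regard $L_d(x)$ as a $d\times d$ matrix over $\End\C^2$. Taking the
adjoint of each entry amounts to the substitution $S^z\mapsto-S^z$,
$S^\pm\mapsto-S^\mp$, and the same holds for $e^{2i\phi S^z}$. This
substitution is the conjugation by
$|m\rangle\mapsto(-1)^{m+(d-1)/2}|-m\rangle$. Entries at different sites
commute, so $\bT_d(x)^\dagger=\bT_d(x)$.
\end{proof}

The \emph{Bethe algebra} $\B\subset\End\V$ is the unital algebra generated by
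$\bS$ and the coefficients of $\bT_d(u)$, $d\le\ell+1$. It is commutative and
closed under adjoints. By a \emph{character} we mean a joint eigenvalue of
$\B$. The value of a character on an operator is denoted by the corresponding
lightface letter; in particular, $T_d\in\Pol$. By \eqref{fus}, a character is
determined by $S$ and $T_2$.

Set $\ba_d=\bT_d^{[1]}/W^{[d]}$. By Lemma~\ref{unitary}, $\ba_d(x)$ is the
trace over $V_d$ of a unitary operator. Hence,
\begin{equation}\label{abound}
\|\ba_d(x)\|\le d .
\end{equation}
The operator $R_2(0)$ is the permutation, and
\[
2i\sin\gm\,R_2(0)R_2'(0)=\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y
+\cos\gm\,(\sigma^z\otimes\sigma^z-1).
\]
Therefore, for $\theta=0$ the operator $\ba_2(0)$ is the twisted cyclic shift,
and the Hamiltonian \eqref{ham} with $\Delta=\cos\gm$, $\omega=e^{2i\phi}$ is
\begin{equation}\label{logder}
\bH=n\cos\gm+2i\sin\gm\;\ba_2(0)^{-1}\ba_2'(0)\in\B .
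\end{equation}

\subsection{Truncation}
From now on we assume that
\begin{equation}\label{twist}
e^{2i\ell\phi}=(-1)^{n+1}.
\end{equation}
The next lemma is a special case of the known truncation identity,
cf.~\cite{KSS}.

\begin{lem}\label{trunc}
We have $\bT_{\ell+1}=\bT_{\ell-1}$. In particular, $\ba_{\ell+1}(x)$ equals
$\ba_{\ell-1}(x)$ times a scalar of modulus one.
\end{lem}
\begin{proof}
Since $\{\ell\}=0$ and $\{\ell-k\}=\{k\}$, the space $V_{\ell+1}$ with the
operators $S^z,S^\pm$ is the direct sum of $V_{\ell-1}$ and the two lines
spanned by $|\pm\ell/2\rangle$. These lines contribute
\[
\bigl(e^{i\ell\phi}+(-1)^ne^{-i\ell\phi}\bigr)
\prod_j i\sigma_j^z\cosh(u-\theta_j)=0
\]
to the trace. By \eqref{sym}, we have $|W^{[\ell+1]}(x)|=|W^{[\ell-1]}(x)|$.
\end{proof}

\section{Charges}\label{sec:charges}

\subsection{Blocks of circuits}
A \emph{circuit} is a product of one- and two-qubit gates acting on $\V$ and on
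ancillary qubits. All our circuits are produced by a classical algorithm, and
$b$ digits of the entries of their gates are computed in time polynomial in $b$
and in the size of the input data. So rounding the gates, or passing to a fixed
universal gate set, preserves all polynomial bounds.

An operator $Z\in\End\V$ is a \emph{block} of a circuit $\mathcal U$ if
$Z=(1\otimes\langle0|)\,\mathcal U\,(1\otimes|0\rangle)$. Adjoints, products,
half-sums of blocks, and their multiples by scalars of modulus at most one, are
blocks. For a product one uses separate ancillas, and the numbers of gates add.

\begin{thm}[\cite{LC}, \cite{GSLW}]\label{qsvt}
Let $Z$ be a block of a circuit with $N$ gates. Each of the following operators
is within $2^{-b}$ of a block of a circuit of size polynomial in $N,n,b$:
\begin{enumerate}
\item[(i)] $e^{iZ}$, if $Z$ is Hermitian;
\item[(ii)] $Z(Z^\dagger Z)^{-1/2}$, if all singular values of $Z$ are at
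least $1/4$.
\end{enumerate}
\end{thm}

\subsection{Tame operators}
Let $A$ be a finite-dimensional space defined over $\overline{\mathbb Q}$.
Consider a function $M(u)\in\End(A\otimes\C^2)$ whose entries are rational
functions of $e^u$ over $\overline{\mathbb Q}$ with no poles for
$e^u\in[0,\infty]$. We call $M$ \emph{tame} if $A$ has a basis over
$\overline{\mathbb Q}$, divided into consecutive groups, in which $M(x)$ is
block upper triangular and its diagonal blocks have norm at most one for all
real $x$.

\begin{lem}\label{tame}
Let $M$ be tame, let $D\in\End A$ have algebraic entries, and set
\[
\bO(u_1,\dots,u_n)=\tr_A\bigl(D\,M_n(u_n)\cdots M_1(u_1)\bigr).
\]
There is an integer $k$, depending only on $M$ and $D$, such that
\[
\|\bO\|\le n^k,\qquad
\|\partial\bO/\partial u_j\|\le n^ke^{-|\Re u_j|}
\]
if all $|\Im u_j|\le n^{-k}$. For rational $u_1,\dots,u_n$, the operator
$n^{-k}\bO$ is a block of a circuit with $O(n)$ gates.
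\end{lem}
\begin{proof}
Multiply the basis vectors of the $p$-th group by $n^{-p}$. This multiplies the
off-diagonal blocks of $M$ by negative powers of $n$. In the new basis,
$\|M(x)\|\le1+c/n$ and $\|M'(u)\|\le ce^{-|\Re u|}$ in a fixed strip around the
real line, with $c$ independent of $n$. Also $\|D\|=O(n^{\dim A})$. The
estimates follow.

Each contraction $M_j(u_j)/(1+2c/n)$ is a corner of a unitary operator acting
on a bounded number of qubits, with one new ancilla. The same holds for $D$
divided by a power of $n$. Finally, $(\dim A)^{-1}\tr_A$ is the expectation in
the maximally entangled state of two copies of $A$.
\end{proof}

\subsection{Definition of the charges}
For $2\le d\le\ell$, set
\[
N_d=W^{[d-1]}W^{[-d-1]},\qquad \bE_d=\bT_d'\,\bT_d^{[-2]}/N_d .
\]
The function $N_d$ has no zeros in the strip $\Sigma=\{0\le\Im u\le\gm\}$, and
$|N_d'/N_d|\le Cn$ there. We call the operators
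\[
\ba_d(x),\qquad\bE_d(x),\qquad\bE_d(x+i\gm),\qquad 2\le d\le\ell,\quad x\in\R,
\]
the \emph{charges}. They belong to $\B$.

\begin{prop}\label{charges}
Every charge, or its adjoint, has the form $\bO(x-\theta_1,\dots,x-\theta_n)$,
where $\bO$ is as in Lemma~\ref{tame} and the pair $(M,D)$ belongs to a finite
list depending only on $\ell$.
\end{prop}
\begin{proof}
For $\ba_d$, take $M=R_d$. Now set
$\nu(x)=\sinh(x+i(d+1)\gm/2)\sinh(x-i(d-1)\gm/2)$ and
\begin{align*}
M(x)&=L_d^{(1)}(x+i\gm)\,L_d^{(2)}(x)/\nu(x),& A&=V_d\otimes V_d,\\
M^0(x)&=1\oplus L_{d-1}^{(1)}(x+i\gm/2)\,L_{d+1}^{(2)}(x+i\gm/2)/\nu(x),&
A^0&=\C\oplus(V_{d-1}\otimes V_{d+1}).
\end{align*}
The superscripts refer to the auxiliary factors. By Lemma~\ref{unitary},
$M^0(x)$ is unitary.

Write $\nu M$ and $\nu M^0$ as $2\times2$ matrices of Laurent polynomials in
$e^x$. Their coefficients make $A$ and $A^0$ into modules over the same free
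algebra, defined over $\overline{\mathbb Q}$. Identity \eqref{hir} at
$u=x+i\gm/2$, taken for $\phi=0$, all $n\ge1$ and all $\theta$, says that every
nonempty word has the same trace on $A$ and on $A^0$. The dimensions agree too.
By the Brauer--Nesbitt theorem, the two modules have the same composition
factors. On a subquotient of $A^0$ the operator $M^0(x)$ acts as a compression
of a unitary operator, and so has norm at most one. Hence $M$ is tame.

Let $\dot M$ be obtained from $M$ by differentiating one of the two factors
$L_d$, and let $D_0=e^{2i\phi S^z}\otimes e^{2i\phi S^z}$. The function
$\left(\begin{smallmatrix}M&\dot M\\0&M\end{smallmatrix}\right)$ is tame. With
$D=\left(\begin{smallmatrix}0&0\\D_0&0\end{smallmatrix}\right)$, it gives
$\bE_d(x+i\gm)$ if the first factor is differentiated, and $\bE_d(x)^\dagger$
if the second one is. By \eqref{twist}, there are finitely many choices of
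$D_0$.
\end{proof}

\section{Orthogonality relation}\label{sec:orth}

In this section, $T=(T_2,\dots,T_\ell)$ is an arbitrary element of
$\Pol^{\ell-1}$. We complete it by setting $T_0=0$, $T_1=W$,
$T_{\ell+1}=T_{\ell-1}$, and define
\begin{equation}\label{rho}
\rho_d(T)=T_2^{[d]}T_d-W^{[d-1]}T_{d+1}^{[1]}-W^{[d+1]}T_{d-1}^{[-1]},
\qquad1\le d\le\ell .
\end{equation}
We always have $\rho_1(T)=0$. If $T$ comes from a character, then all
$\rho_d(T)$ vanish by \eqref{fus} and Lemma~\ref{trunc}. Set $w_d=1$ for
$d<\ell$ and $w_\ell=1/2$. Integrals without limits are taken over the real
line.

\begin{prop}\label{orth}
Let $T,\tilde T\in\Pol^{\ell-1}$ and $T_2-\tilde T_2\in\Pol_0$. Set
$v=(T_2-\tilde T_2)/(W^{[1]}W^{[-1]})$. Then
\begin{equation}\label{orthf}
\sum_{d=1}^\ell w_d\int|v^{[d]}|^2\,T_d\tilde T_d\,dx=
\sum_{d=2}^\ell w_d\,\Re\int v^{[-d]}\,
\frac{\rho_d(T)\tilde T_d-\rho_d(\tilde T)T_d}{W^{[d+1]}W^{[d-1]}}\,dx .
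\end{equation}
In particular, the left-hand side vanishes for two characters with the same
value of $\bS$.
\end{prop}
\begin{proof}
Set $h_d=(T_{d+1}^{[1]}\tilde T_d-\tilde T_{d+1}^{[1]}T_d)/W^{[d+1]}$, so that
$h_0=0$. Formula \eqref{rho} gives
\begin{equation}\label{green}
v^{[d]}\,T_d\tilde T_d=h_d-h_{d-1}^{[-1]}+
\frac{\rho_d(T)\tilde T_d-\rho_d(\tilde T)T_d}{W^{[d+1]}W^{[d-1]}} .
\end{equation}
Set $g_d=v^{[-d]}h_d$ and $B_d=\int g_d\,dx$. Since
$T_2-\tilde T_2\in\Pol_0$, the functions $g_d$ and all integrands in
\eqref{orthf} are $O(e^{-2|\Re u|})$ at infinity.

The denominator of $g_d$ is $W^{[1-d]}W^{[-1-d]}W^{[d+1]}$. For $d=1$ the first
factor cancels, because $h_1=(T_2-\tilde T_2)^{[1]}W/W^{[2]}$. Therefore $g_d$
has no poles on the real line for $1\le d\le\ell$, and no poles in the strip
$-\gm/2\le\Im u\le0$ for $1\le d\le\ell-1$. Shifting the contour, we get
\[
\int v^{[-d]}h_{d-1}^{[-1]}\,dx=\int g_{d-1}^{[-1]}\,dx=B_{d-1},
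\qquad 1\le d\le\ell .
\]
Multiply \eqref{green} by $w_dv^{[-d]}$, integrate, and sum over $d$. The terms
containing $h$ add up to $(B_\ell+B_{\ell-1})/2$.

It remains to show that this number is purely imaginary. Since
$T_{\ell+1}=T_{\ell-1}$, we have
\[
g_\ell=v^{[-\ell]}\,
\frac{T_{\ell-1}^{[1]}\tilde T_\ell-\tilde T_{\ell-1}^{[1]}T_\ell}{W^{[\ell+1]}},
\qquad
g_{\ell-1}^{[-1]}=-\,v^{[-\ell]}\,
\frac{T_{\ell-1}^{[-1]}\tilde T_\ell-\tilde T_{\ell-1}^{[-1]}T_\ell}{W^{[\ell-1]}} .
\]
By \eqref{sym}, $v^{[\ell]}/W^{[-\ell-1]}=v^{[-\ell]}/W^{[\ell-1]}$. Thus
$\overline{g_\ell(x)}=-g_{\ell-1}^{[-1]}(x)$ and
$\overline{B_\ell}=-B_{\ell-1}$.

For two characters with the same value of $\bS$, we have
$T_2-\tilde T_2\in\Pol_0$ by Lemma~\ref{herm}.
\end{proof}

\section{Separation of characters}\label{sec:sep}

\subsection{Auxiliary lemma}
The charges will control the logarithmic derivative of $\tilde T_d/T_d$ on the
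set where a certain function $F$ is not small. That set need not be connected.
The next lemma determines the constants of integration. Let
$\Pi=\{u=x+iy\mid0\le y\le\gm/2\}$.

\begin{lem}\label{aux}
For every $\eta\in(0,1)$ there is $c>0$ with the following property. Let
$K\ge1$ and $0<\ep\le cK^{-20}$. Let $F$ be a holomorphic function on $\Pi$
with $|F|,|F'|\le K$, which is either constant or takes each value at most $K$
times. Let $r$ be a holomorphic function without zeros on
$\Omega=\{u\in\Pi\mid|F(u)|>K\ep\}$. Assume that at the points of $\Omega$
\begin{enumerate}
\item[(a)] $|F|^2\,|r'/r|\le K\ep$;
\item[(b)] $|1-r|\cdot\bigl||F-1|^2-1\bigr|\le K\ep$, if $y=0$;
\item[(c)] $|1-r|^2\,|F|\le K\ep$, if $y=\gm/2$.
\end{enumerate}
Then $|1-r(x)|\le\eta$ at every real point $x$ with $|F(x)|>\eta$.
\end{lem}
\begin{proof}
Suppose that $|F(x_0)|>\eta$ and $|1-r(x_0)|>\eta$. In this proof, implied
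constants depend only on $\eta$. Set $\delta=c_0K^{-3}$ and $X=K^9/c_0$, where
$c_0\le\eta/8$ is chosen at the end, and take $c$ small in terms of $c_0$ and
$\eta$. In particular, $K\ep/\delta<(\eta/8)^2$.

Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to
$1$ on $[2,\infty)$. Set
\begin{gather*}
q(z)=(|z-1|^2-1)\,\chi(|z|/\delta),\qquad f=q\circ F,\\
\kappa_1=\chi(8|1-r|/\eta),\qquad\kappa_2=1-\chi(|x-x_0|/X).
\end{gather*}
The function $f$ is supported in the subset $\{|F|\ge\delta\}$ of $\Omega$. Its
Laplacian is $\nabla^2f=(\nabla^2q)(F)\,|F'|^2$. We estimate in two ways the
integral
\[
J=\iint_\Pi\kappa_1\kappa_2\;y\,\nabla^2f\;dx\,dy .
\]
We will use that $\iint_{\{|F|\le t\}}|F'|^2\le\pi Kt^2$ by the area formula.

\emph{Upper bound.} Apply the divergence theorem to the smooth compactly
supported vector field $\kappa_1\kappa_2\,(y\nabla f-f\nabla y)$. By (c), the
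field vanishes on the upper boundary of $\Pi$. By (b), $\kappa_1f=O(K\ep)$ on
the real line, so the flux through it is $O(XK\ep)$. We have $f=O(K^2)$ and
$\nabla f=O(K|F'|)$. Where $\nabla\kappa_1\ne0$ we have $|r|\le2$, so (a) gives
$\nabla\kappa_1=O(K\ep/\delta^2)$ on the support of $f$. Hence the term with
$\nabla\kappa_1$ is $O(XK^3\ep/\delta^2)$. The vector $\nabla\kappa_2$ is
horizontal, so the term containing it is
\[
O\Bigl(\frac KX\iint_{|x-x_0|\le2X}|F'|\Bigr)=O(K^{5/2}X^{-1/2})
\]
by the Cauchy--Schwarz inequality. Altogether,
$J=O\bigl((c\,c_0^{-3}+c_0^{1/2})K^{-2}\bigr)$.

\emph{Lower bound.} For $|z|\le2\delta$ we have $\nabla^2q=O(1/\delta)$, so the
set $\{|F|\le2\delta\}$ contributes $O(K\delta)=O(c_0K^{-2})$ to $J$. Outside
this set $\nabla^2f=4|F'|^2\ge0$.

Let $|x-x_0|\le\eta/2K$. Then $|F|\ge\eta/2$ on the segment from $x_0$ to $x$.
Follow this segment, and then go upwards in $\Pi$ as long as $|F|\ge\eta/4$. By
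(a), $r=r(x_0)(1+O(K\ep))$ along this path. Hence $|1-r|\ge\eta/2$ and
$\kappa_1=\kappa_2=1$ on it. By (c), the path cannot reach the upper boundary,
so it ends at a height $y(x)$ where $|F|=\eta/4$. Thus
$\int_0^{y(x)}|F'|\,dy\ge\eta/4$. The heights below $\eta/8K$ account for at
most $\eta/8$, and $y(x)\le1$. It follows that
\[
\int_0^{y(x)}y\,|F'|^2\,dy\ge\frac\eta{8K}\Bigl(\frac\eta8\Bigr)^2 .
\]
Integrating over $x$, we obtain $J\ge\bigl(\eta^4/128-O(c_0)\bigr)K^{-2}$.

The two bounds are incompatible if first $c_0$ and then $c$ are small enough.
\end{proof}

\subsection{Separation by the charges}

\begin{thm}\label{sep}
There is a constant $C$ such that the following holds for all $n\ge3$ and all
$\theta\in\R^n$. If two distinct characters of $\B$ agree on $\bS$, then their
values on some charge differ by more than $n^{-C}$.
\end{thm}
\begin{proof}
Let $T_d$ and $\tilde T_d$ be the values of two characters which agree on $\bS$
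and differ by at most $\ep=n^{-C_0}$ on every charge. We will show that
$T_2=\tilde T_2$ if $C_0$ is large. Fix $d$ with $2\le d\le\ell$, and set
\[
F=\frac{T_dT_d^{[-2]}}{N_d},\qquad
Y=\frac{T_{d-1}^{[-1]}T_{d+1}^{[-1]}}{N_d},\qquad r=\frac{\tilde T_d}{T_d}.
\]
By \eqref{hir}, $F=1+Y$. Define $\tilde F$ similarly.

\emph{Step 1.} We check the hypotheses of Lemma~\ref{aux} with $K=n^C$, where
$C$ does not depend on $C_0$.

The functions $F$ and $E_d$ are holomorphic and bounded in $\Sigma$. The
function $F$ is rational in $e^{2u}$ of degree at most $2n$, and
$F(\bar u+i\gm)=\overline{F(u)}$. On the real line, $Y$ equals
$\overline{a_{d-1}a_{d+1}}$ times a factor of modulus one which is the same for
both characters. Recall that $a_1=1$. By \eqref{abound}, Lemmas~\ref{trunc},
\ref{tame}, Proposition~\ref{charges} and the maximum principle, we have in
$\Sigma$
\[
|F|\le\ell^2,\qquad|F-\tilde F|\le C\ep,\qquad
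|E_d|\le n^C,\qquad|E_d-\tilde E_d|\le\ep .
\]
Since $F'(u)=E_d(u)+\overline{E_d(\bar u+i\gm)}-F(u)N_d'(u)/N_d(u)$, we also
have $|F'|\le n^C$.

Where $|F|>K\ep$, we have $|\tilde F|\ge|F|/2$. So $r$ has neither zeros nor
poles there, and the formula $r'/r=\tilde E_d/\tilde F-E_d/F$ gives (a). At
$u=x+i\gm/2$ we have $|1-r|^2|F|=|a_d(x)-\tilde a_d(x)|^2$, which gives (c).

To prove (b), let $e=d\pm1$ and $e\le\ell$. By \eqref{hir}, on the real line
\[
(1-r)\,(|a_e|^2-1)=\frac{(T_d-\tilde T_d)\,T_{2e-d}}{W^{[e]}W^{[-e]}} .
\]
The right-hand side is zero for $e=1$. For $e\ge2$ it is holomorphic and
bounded in the strip $|\Im u|\le\gm/2$, and its modulus at $u=x\pm i\gm/2$
equals $|a_d(x)-\tilde a_d(x)|\,|a_{2e-d}(x)|\le C\ep$. Therefore
$|1-r|\cdot\bigl||a_e|^2-1\bigr|\le C\ep$ on the real line. For $d=\ell$ this
holds also with $e=\ell+1$, since $|a_{\ell+1}|=|a_{\ell-1}|$. Now (b) follows
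from the equality $|F-1|^2=|a_{d-1}|^2|a_{d+1}|^2$.

Apply Lemma~\ref{aux} with $\eta=1/4\ell^2$. At each real point, either
$|F|\le\eta$ or $|T_d-\tilde T_d|\le\eta|T_d|$. In both cases,
\begin{equation}\label{pointwise}
(T_d-\tilde T_d)^2\,|F|\le\tfrac12\,(T_d^2+\tilde T_d^2).
\end{equation}

\emph{Step 2.} Let $v$ be as in Proposition~\ref{orth}, and set
\[
m_d=\int|v^{[d]}|^2(T_d^2+\tilde T_d^2)\,dx,\qquad
D_d=\int|v^{[d]}|^2(T_d-\tilde T_d)^2\,dx,\qquad
m=\sum_{d=1}^\ell w_dm_d .
\]
Proposition~\ref{orth} says that $m=\sum_{d=2}^\ell w_dD_d$. By \eqref{sym} and
Lemma~\ref{trunc}, $m_{\ell+1}=m_{\ell-1}$.

Insert $1=F-Y$ into the integral $D_d$. By \eqref{pointwise},
\[
D_d\le\frac{m_d}2+\Bigl|\int v^{[d]}v^{[-d]}(T_d-\tilde T_d)^2\,Y\,dx\Bigr| .
\]
The last integrand decays exponentially and has no poles in $\Pi$. Indeed, its
denominator consists of the factors $W^{[\pm d\pm1]}$. Since $\ell\ge3$, the
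only one with zeros in $\Pi$ is $W^{[-1]}$ for $d=2$. It occurs once, in
$v^{[-2]}$, and cancels with the factor $T_1^{[-1]}$ of $Y$. Move the contour
to the line $\Im u=\gm/2$. The modulus of the integrand at $x+i\gm/2$ is
\[
|v^{[d+1]}T_{d+1}|\cdot|v^{[d-1]}T_{d-1}|\cdot|a_d-\tilde a_d|^2,
\]
evaluated at $x$. Hence
$D_d\le m_d/2+\ep^2\sqrt{m_{d-1}m_{d+1}}\le m_d/2+2\ep^2m$.

Summing over $d$, we get $m\le(1/2+2\ell\ep^2)\,m$. Thus $m=0$. In particular,
$m_1=0$ and $v=0$.
\end{proof}

\subsection{Finite families}

\begin{cor}\label{finite}
There is a number $g=n^{-C}$ with the following property. For every integer
$R\ge1$ there is a tuple $\bG(\theta)=(\bG_1(\theta),\dots,\bG_m(\theta))$,
$m\le n^CR$, of operators such that
\begin{enumerate}
\item[(i)] they are holomorphic for $|\Im\theta_j|\le n^{-C}$, with first
derivatives of norm at most $n^C$;
\item[(ii)] for real $\theta$ they are Hermitian elements of $\B$ of norm at
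most $1/2$, and for rational $\theta$ they are blocks of circuits of polynomial
size;
\item[(iii)] for $\theta\in[-R,R]^n$, the values of two distinct characters on
$\bG(\theta)$ are at Euclidean distance at least $g$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\theta\in[-R,R]^n$. By Lemma~\ref{tame}, the derivative of a charge with
respect to $x$ has norm at most $n^C\min(1,e^{R-|x|})$. So at the cost of
halving the bound in Theorem~\ref{sep}, we may restrict $x$ to the set
$n^{-C_1}\Z\cap[-R-C_1n,R+C_1n]$, with a suitable integer $C_1$. Take $\bS$ and
the operators $(\bO+\bO^\dagger)/2$, $(\bO-\bO^\dagger)/2i$ for these charges
$\bO$, and divide all of them by a common power of $n$. The operator
$\bO(\theta)^\dagger$ extends holomorphically as $\bO(\bar\theta)^\dagger$.
\end{proof}

\begin{lem}\label{pert}
Let $\bG$ and $\bG'$ be two $m$-tuples, each consisting of commuting Hermitian
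operators on $\V$. Let $\bG$ have an orthonormal eigenbasis $\psi_I$ whose
eigenvalues $\xi_I\in\R^m$ are at pairwise distances at least $g$. Let
$\sum_k\|\bG_k-\bG_k'\|^2\le\lambda^2$, where $\lambda\le g/10$. Then $\bG'$
has an orthonormal eigenbasis $\psi_I'$ with eigenvalues $\xi_I'$ such that
\[
|\xi_I-\xi_I'|\le\lambda,\qquad
|\langle\psi_I,\psi_I'\rangle|^2\ge1-2\lambda^2/g^2 .
\]
In particular, the eigenvalues $\xi_I'$ are distinct.
\end{lem}
\begin{proof}
Let $\psi'$ be a unit eigenvector of $\bG'$ with eigenvalue $\xi'$. Then
\[
\sum_I|\xi_I-\xi'|^2\,|\langle\psi_I,\psi'\rangle|^2
=\sum_k\|(\bG_k-\bG_k')\psi'\|^2\le\lambda^2 .
\]
Thus one $\xi_I$ is within $\lambda$ of $\xi'$, and the other basis vectors
have total weight at most $\lambda^2/(g-\lambda)^2\le2\lambda^2/g^2<1/2$ in
$\psi'$. Orthogonal vectors $\psi'$ therefore give different labels $I$.
\end{proof}

\subsection{Simplicity of the spectrum and labels}\label{labels}
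We label eigenvectors by sending the inhomogeneities far apart, as is done for
rational chains in \cite{CLV}. Set $\theta(\tau)=(\tau,2\tau,\dots,n\tau)$. For
$I\in\{\pm1\}^n$, let $|I\rangle$ be the basis vector with
$\sigma_j^z|I\rangle=I_j|I\rangle$, and set
\[
\alpha_j(I)=\phi+\frac\gm2\,(I_1+\dots+I_j-I_{j+1}-\dots-I_n),
\qquad j=0,\dots,n .
\]
By \eqref{twist}, $e^{2i\ell\alpha_j}=-1$. Hence
$\alpha_j\in\gm\,(\Z+\frac12)$ and
\begin{equation}\label{nonres}
|\sin\alpha_j|\ge\sin(\gm/2).
\end{equation}
Define diagonal operators by
$\bA_j(\infty)|I\rangle=2\cos\alpha_j(I)\,|I\rangle$. As $x\to\pm\infty$, we
have $R_2(x)=\exp\bigl(\pm i\gm(S^z\otimes\sigma^z-\frac12)\bigr)+O(e^{-|x|})$.
Therefore
\begin{equation}\label{asym}
\bigl\|e^{i\gm(2j-n)/2}\,\ba_2\bigl((j+\tfrac12)\tau\bigr)-\bA_j(\infty)\bigr\|
\le Cne^{-\tau/2}.
\end{equation}
Let $\bA_j(\tau)$ be the Hermitian part of the first operator in \eqref{asym}.
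Let $\bA(\tau)$ be the tuple $(\bS,\bA_0(\tau),\dots,\bA_n(\tau))$ divided by a
fixed power of $n$, so that it has property (ii) of Corollary~\ref{finite}.
Define $\bA(\infty)$ in the same way.

\begin{thm}\label{simple}
For every $\theta\in\R^n$, all joint eigenspaces of $\B$ are one-dimensional.
They depend continuously on $\theta$.
\end{thm}
\begin{proof}
Suppose that $I$ and $I'$ have the same sum and first differ at the position
$j$. Then $\alpha_{j-1}(I)=\alpha_{j-1}(I')$, and by \eqref{nonres},
\[
|\cos\alpha_j(I)-\cos\alpha_j(I')|=2\sin\gm\,|\sin\alpha_{j-1}(I)|
\ge2\sin\gm\sin(\gm/2).
\]
Decreasing $g=n^{-C}$ if necessary, we conclude that the $2^n$ eigenvalues of
$\bA(\infty)$ are at pairwise distances at least $g$. By \eqref{asym} and
Lemma~\ref{pert}, $\B$ has simple spectrum at $\theta(\tau)$ for
$\tau\ge C\log n$.

Now join such a point to any $\theta$ by a segment, choose $R$ so that the
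segment lies in $[-R,R]^n$, and subdivide it into small equal steps. If $\B$
has simple spectrum at one point of the subdivision, then it has simple
spectrum at the next one, by Corollary~\ref{finite} and Lemma~\ref{pert}.
Lemma~\ref{pert} also gives continuity.
\end{proof}

Denote by $\psi_I(\tau)$, $\tau\ge0$, a unit vector in the continuous family of
eigenlines at $\theta(\tau)$ which tends to $\C|I\rangle$ as $\tau\to\infty$.
By \eqref{logder}, the vectors $\psi_I=\psi_I(0)$ form an orthonormal
eigenbasis of $\bH$. Denote the corresponding eigenvalues by $\mathcal E_I$.

\section{Applications}\label{sec:appl}

In this section, $\bH$ is the Hamiltonian \eqref{ham} with the parameters
\eqref{range}, and $\ell$ is fixed.

\subsection{Diagonalizing circuit}

\begin{thm}\label{circuit}
Given $n$ and $b$, one can construct in time polynomial in $n,b$ a circuit
$\mathcal U$ with the following property. There is a unitary operator $U$ on
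$\V$ such that $U|I\rangle\in\C\,\psi_I$ for all $I$, and
\[
\bigl\|\,\mathcal U(\zeta\otimes|0\rangle)-U\zeta\otimes|0\rangle\bigr\|
\le2^{-b}\,\|\zeta\|\qquad\text{for all }\zeta\in\V .
\]
\end{thm}

The proof is a coherent variant of the Zeno method of \cite{AT}, \cite{BKS},
applied to all eigenvectors at once. It needs no knowledge of the eigenvalues.

\begin{proof}
Let $\bG,\bG'$ be as in Lemma~\ref{pert}, with all operators of norm at most
$1/2$. For $Z\in\End\V$, set
\[
\Phi_k(Z)=\tfrac12\bigl(e^{i\bG_k'}Ze^{-i\bG_k}+e^{-i\bG_k'}Ze^{i\bG_k}\bigr).
\]
If $Z$ is a block of a circuit, then $\Phi_k(Z)$ is a block of a circuit which
uses the given one exactly once, together with four exponentials controlled by
a new ancilla. The matrix elements of $Z=(\Phi_1\cdots\Phi_m)^p(1)$ are
\[
\langle\psi_I',Z\psi_J\rangle=\langle\psi_I',\psi_J\rangle
\prod_{k=1}^m\cos^p(\xi'_{I,k}-\xi_{J,k}).
\]
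For $|t|\le1$ we have $1-t^2/2\le\cos t\le e^{-t^2/2}$. Hence, if $p\ge2/g^2$,
then
\begin{equation}\label{step}
\Bigl\|Z-\sum_Iz_I\,|\psi_I'\rangle\langle\psi_I|\Bigr\|\le2^ne^{-pg^2/4},
\qquad1-2p\lambda^2\le|z_I|\le1 .
\end{equation}

Let $C_2$ be a large integer, $\tau_0=C_2(n+b)$ and
$p=\lceil\tau_0/g^2\rceil$. First apply this construction to the pair
$\bA(\infty),\bA(\tau_0)$. By \eqref{asym}, we have $\lambda\le g/10$ and
$2p\lambda^2\le1/8$ at this step.

Next take the tuple of Corollary~\ref{finite} with $R=n\tau_0$. Let
$\Lambda\ge1$ be a Lipschitz constant of $\bG(\theta(\tau))$ for the distance
used in Lemma~\ref{pert}. It is polynomial in $n,\tau_0$. Go from $\tau_0$ to
$0$ in $N=\lceil16p\Lambda^2\tau_0^2\rceil$ equal steps. Each of them has
$\lambda=\Lambda\tau_0/N\le g/10$, and $2p\lambda^2N\le1/8$.

By \eqref{step}, the product $Z_*$ of the resulting $N+1$ contractions is
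within $(N+1)2^ne^{-\tau_0/4}$ of an operator
\[
\sum_Ic_I\,|\psi_I\rangle\langle I|,\qquad3/4\le|c_I|\le1 .
\]
Set $U=\sum_I(c_I/|c_I|)\,|\psi_I\rangle\langle I|$. By Theorem~\ref{qsvt}(i),
$Z_*$ is, up to an error $e^{-\tau_0}$, a block of a circuit of polynomial
size. Apply Theorem~\ref{qsvt}(ii) to this block. The binomial series shows
that $Z\mapsto Z(Z^\dagger Z)^{-1/2}$ is Lipschitz, with an absolute constant,
on operators with singular values in $[1/4,1]$. So for large $C_2$ we obtain a
circuit $\mathcal U$ of polynomial size whose block is within $2^{-2b-1}$ of
$U$. Since $U$ and $\mathcal U$ are unitary, this implies the required
inequality.
\end{proof}

\subsection{Computation of the energies}
Let $\tau_1=C_3n$, where the integer $C_3$ is chosen in the proof of
Lemma~\ref{start}. Fix $I$. For $0\le\tau\le\tau_1$, let
$T(\tau)=(T_2,\dots,T_\ell)$ be the eigenvalues of the transfer matrices on
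$\psi_I(\tau)$. We identify an exponential polynomial with the vector of its
coefficients. We have $\|T(\tau)\|\le2^{n^C}$. The two extreme coefficients of
$T_2$ are known from Lemma~\ref{herm}. The remaining coefficients of $T(\tau)$
solve the quadratic system $\rho_2=\dots=\rho_\ell=0$, see \eqref{rho}.

We will use the following standard form of Newton's method. Let $t_*$ be a zero
of a real quadratic map $f$ in polynomially many variables. Suppose that the
second derivative of $f$ has norm at most $B\ge1$ and that
$\|Df(t_*)\dot t\|\ge\|\dot t\|/B$ for all $\dot t$. Let $t_0$ be within
$1/(100B^2)$ of $t_*$, and let $J$ be the least squares left inverse of
$Df(t_0)$. Then each step of the iteration $t\mapsto t-Jf(t)$, started at
$t_0$, at least halves the distance to $t_*$. So $b$ digits of $t_*$ are
computed from $t_0$ in time polynomial in $b$, $\log B$ and the size of the
data.

\begin{lem}\label{cond}
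Let $\dot\rho$ be the derivative of $(\rho_2,\dots,\rho_\ell)$ at $T(\tau)$ in
a direction $\dot T\in\Pol_0\times\Pol^{\ell-2}$. Then
$\|\dot T\|\le2^{n^C}\|\dot\rho\|$.
\end{lem}
\begin{proof}
For $1\le|k|\le\ell+1$, the number $|W^{[k]}(x)|\,e^{-n|x|}$ lies between
$2^{-n^C}$ and $2^{n^C}$. Also, the coefficients of any $f\in\Pol$ are bounded
by $2^{Cn}$ times the norm of $f^{[1]}$ in $L^2[0,1]$.

Apply \eqref{orthf} to the pair $T(\tau)+s\dot T$, $T(\tau)$, and compare the
coefficients of $s^2$. On the left all terms are nonnegative, and the term with
$d=1$ is
\[
\int|\dot T_2^{[1]}/W^{[2]}|^2\,dx\ge2^{-n^C}\|\dot T_2\|^2 .
\]
The right-hand side is at most $2^{n^C}\|\dot T_2\|\,\|\dot\rho\|$. This bounds
$\dot T_2$. The linearization of \eqref{rho} expresses
$W^{[d-1]}\dot T_{d+1}^{[1]}$ via $\dot\rho_d$, $\dot T_2$, $\dot T_d$ and
$\dot T_{d-1}$. Restricting it to $[0,1]$, we bound
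$\dot T_3,\dots,\dot T_\ell$ successively.
\end{proof}

Lemma~\ref{cond} alone permits only exponentially small steps in $\tau$. Large
steps come from the separation theorem.

\begin{lem}\label{tube}
There is $\varrho=n^{-C}$ such that for every $\tau_*\in[0,\tau_1]$ the
function $T(\tau)$ extends holomorphically to the disc
$|\tau-\tau_*|\le\varrho$ and is bounded there by $2^{n^C}$.
\end{lem}
\begin{proof}
Take the tuple of Corollary~\ref{finite} with $R=n\tau_1$, and let $\xi$ be its
eigenvalue on $\psi_I(\tau_*)$. Set
$\mathbf Q(\tau)=\sum_k(\bG_k(\theta(\tau))-\xi_k)^2$. The Hermitian operator
$\mathbf Q(\tau_*)$ has the simple eigenvalue $0$, and its other eigenvalues
are at least $g^2$. For a suitable $\varrho=n^{-C}$, we have
$\|\mathbf Q(\tau)-\mathbf Q(\tau_*)\|\le g^2/4$ in the disc. The Riesz
projection $P(\tau)$ of $\mathbf Q(\tau)$ for the circle of radius $g^2/2$
about $0$ is then holomorphic, of rank one, and of norm at most $2$. For real
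$\tau\ge0$ its image is $\C\,\psi_I(\tau)$. The required extension is given by
$\tr\bigl(P(\tau)\bT_d(u)\bigr)$.
\end{proof}

\begin{lem}\label{start}
One can compute $b$ digits of $T(\tau_1)$ in time polynomial in $n,b$.
\end{lem}
\begin{proof}
Take $\tau=\tau_1$ and write
\[
\frac{T_2(u)}{W(u)}=\frac{y_0+y_n}2
+\sum_{j=1}^n\frac{y_j-y_{j-1}}2\,\coth(u-\theta_j).
\]
By Lemma~\ref{herm}, $y_0=2\cos\alpha_0$ and $y_n=2\cos\alpha_n$. Evaluate this
formula at $u=(j+\frac12)\tau+i\gm/2$. Since
$|\langle I|\psi_I(\tau)\rangle|\ge1/2$, estimate \eqref{asym} yields
$|y_j-2\cos\alpha_j|\le n^Ce^{-\tau/2}$ for all $j$.

Identity \eqref{hir} for $d=2$ gives
$T_2^{[1]}T_2^{[-1]}=W^{[2]}W^{[-2]}$ at $u=\theta_j$. Multiply this by
$4\sin^2(\gm/2)/(W^{[1]}W^{[-1]})(\theta_j)$. For $j=1,\dots,n-1$ we get
explicit quadratic equations for $y_1,\dots,y_{n-1}$. Their coefficients are
within $n^Ce^{-2\tau}$ of those of the equations
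\[
y_j^2+y_{j-1}^2-2\cos\gm\;y_jy_{j-1}=4\sin^2\gm .
\]
At the point $y_j=2\cos\alpha_j$, the Jacobian matrix of the latter system is
lower bidiagonal with bounded entries. Its diagonal entries are
$-4I_j\sin\gm\sin\alpha_{j-1}$. By \eqref{nonres}, its inverse has norm at most
$2^{Cn}$, where $C$ does not depend on $C_3$. So for large $C_3$, Newton's
method started at this point computes $y_1,\dots,y_{n-1}$. This gives $T_2$,
and \eqref{fus} gives $T_3,\dots,T_\ell$ by division of polynomials.
\end{proof}

\begin{thm}\label{energy}
Given $I\in\{\pm1\}^n$ and $b$, a deterministic classical algorithm computes
$\mathcal E_I$ with error at most $2^{-b}$ in time polynomial in $n,b$.
\end{thm}
\begin{proof}
By Lemma~\ref{cond}, there is $\ep_0=2^{-n^C}$ such that Newton's method
computes $T(\tau)$ to any precision in polynomial time from any approximation
with error at most $2\ep_0$. Call an approximation with error at most $\ep_0$ a
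\emph{seed}. Lemma~\ref{start} provides a seed at $\tau_1$. We may assume that
$1/\varrho$ is an integer. We show how to pass from a seed at
$\tau_*\ge\varrho/4$ to a seed at $\tau_*-\varrho/4$.

Let $p$ be a large fixed power of $n$, and let $s=2^{-p}$. Consider the nodes
$\tau_*-js$, $j=0,\dots,p-1$. They lie within $\varrho/8$ of $\tau_*$. By
Lemma~\ref{tube} and the Cauchy estimate, the given seed is within $2\ep_0$ of
the value of $T$ at each node. Hence these values can be computed to any
precision. By Hermite's integral formula on the circle
$|\tau-\tau_*|=\varrho$, the polynomial interpolating them differs from $T$ at
$\tau_*-\varrho/4$ by at most $2^{n^C}(3/7)^p\le\ep_0/2$. The Lagrange weights
are at most $s^{-p}$. Thus polynomially many digits at the nodes suffice to
produce the new seed.

The precision required does not grow from one step to the next. After
$4\tau_1/\varrho$ steps we have a seed at $\tau=0$. We refine it and use
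\eqref{logder}, where $|a_2(0)|=1$.
\end{proof}

\subsection{Time evolution}

\begin{cor}\label{ff}
For any real $t$, the operator $e^{-it\bH}$ is implemented with error at most
$2^{-b}$ by a circuit of size polynomial in $n$, $b$ and $\log(2+|t|)$. The
circuit is constructed in polynomial time from a $2^{-b}/(100n)$-approximation
to $t$.
\end{cor}
\begin{proof}
Since $\|\bH\|\le3n$, we may replace $t$ by the given approximation. Let $U$ be
as in Theorem~\ref{circuit}, with $b+3$ in place of $b$. Then
$e^{-it\bH}=UDU^\dagger$, where $D|I\rangle=e^{-it\mathcal E_I}|I\rangle$. To
apply $D$, run the algorithm of Theorem~\ref{energy} reversibly with
$b+\lceil\log_2(2+|t|)\rceil+3$ digits, apply the phase, and undo the
computation.
\end{proof}

\begin{rem}
Conjugation by the product of $\sigma_j^z$ over the even sites transforms the
Hamiltonian with parameters $(\Delta,\omega)$ into minus the Hamiltonian with
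parameters $(-\Delta,(-1)^n\omega)$. Hence Theorems~\ref{circuit},
\ref{energy} and Corollary~\ref{ff} hold also for $\Delta=-\cos(\pi/\ell)$ and
$\omega^\ell=(-1)^{n\ell+n+1}$.
\end{rem}

\end{document}
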